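\documentclass[a4paper,11pt,headings=small,abstract]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\bP}{\mathbf P}
\newcommand{\bR}{\mathbf R}
\newcommand{\sco}{\mathfrak s}
\newcommand{\uT}{{\underline T}}
\newcommand{\oT}{{\overline T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Hel}{Hel}
\DeclareMathOperator{\Var}{Var}
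\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{\fontsize{16}{19}\selectfont Asymptotic efficiency of denoising diffusion models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nonparametric guarantees for denoising diffusion models have so far been convergence rates, which in dimension three and higher are slower than $n^{-1/2}$. They leave open whether generated samples can replace the training data in a statistical analysis. We prove that they can. A single ReLU score network with a linear skip connection, trained by penalised denoising score matching, generates a law $\hat P_n$ for which $\sqrt n(\hat P_n-P_0)$ converges to the $P_0$-Brownian bridge over H\"older balls of any order above $d/2$, provided that the root density has Sobolev smoothness $s>d/2$. All smooth statistics of the generated law are thus simultaneously asymptotically normal and efficient, with no debiasing. This holds for reflected diffusions on smooth bounded domains and compact manifolds, and for the Ornstein--Uhlenbeck model with data on an unknown smooth $d$-dimensional submanifold. The density may vanish, and the estimator uses neither $s$ nor $d$. The same estimator attains the minimax exponents in a whole scale of integral probability metrics. The proofs rest on a dimension-free expansion which identifies the error of a generated statistic with a directional derivative of the training loss, up to terms of second order.
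\end{abstract}

\section{Introduction}\label{sec:intro}
Denoising diffusion models \cite{ho20,song21} produce new data by running a noising process backwards in time, with a drift that is learned from a sample by score matching. Their reflected variants \cite{lou23,fishman23} keep the dynamics inside a prescribed domain. In either case the result of training is a probability measure $\hat P_n$, and this measure is seldom examined as a whole. Users compute statistics of generated samples, such as means and covariances of features, kernel discrepancies or regression coefficients.

It is therefore important to know how much information about the data distribution $P_0$ survives the passage from the sample to the generator. The empirical measure $P_n$ estimates a bounded statistic with a Gaussian error of order $n^{-1/2}$. Bounds in total variation or Wasserstein distance only control the corresponding error of $\hat P_n$ at a nonparametric rate, and they provide no limit law. The concern is not merely technical. For other deep generative models, a loss of the $n^{-1/2}$ rate has been observed empirically \cite{decr23}, and corrections targeted at a prespecified statistic have been developed in response \cite{decr24}.

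\paragraph{Related work}
The minimax theory of diffusion models starts with Oko, Akiyama and Suzuki \cite{oko23}. For densities of smoothness $s$ in dimension $d$, they obtain the exponent $s/(2s+d)$ in total variation and, up to an arbitrarily small loss, the exponent $(s+1)/(2s+d)$ in Wasserstein-1 distance. Later work has removed logarithmic factors \cite{dou24}, weakened the assumptions on the density \cite{zhang24,steph25,gao26} and treated data on or near manifolds \cite{tang24,azangulov24,yakovlev25,fu26}. Our starting point is the paper of Holk, Strauch and Trottner \cite{holk24}, who prove the total variation rate for reflected diffusions on smooth convex domains. They assume that
\begin{enumerate}[label=(\roman*)]
\item the density has integer Sobolev smoothness $s>d/2$;
\item it is bounded away from zero;
\item it is constant near the boundary.
\end{enumerate}
In \cite{holk26}, the same authors obtain Wasserstein rates for data on a linear subspace of a cube. As in \cite{oko23,tang24}, this requires a separate network on each of logarithmically many time windows, with sizes tuned to $s$ and $d$.

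Much less is known about distributional limits. Chewi et al.\ \cite{chewi25} prove efficiency of denoising score matching in parametric models, where the candidate scores are the exact scores of the diffused model densities. Miyatake \cite{miyatake26} computes asymptotic variances for linear score classes of fixed dimension. The generative bootstrap \cite{lin26} concerns the fluctuations of synthetic samples around the fitted law, which is a different matter from the fluctuations of that law itself. We are not aware of a limit theorem for the law generated from a nonparametric class of score networks.

For classical density estimators, the combination of an optimal rate with efficiency for many functionals is the \emph{plug-in property} of Bickel and Ritov \cite{bickel03}. It is known for maximum likelihood and wavelet estimators \cite{nickl07,gine09}. The idea of deriving it from approximate first-order conditions comes from the theory of sieves \cite{shen97}, see also \cite{vdl23}. These arguments do not apply directly to diffusion models. Score matching does not maximise the likelihood of the generated law, that law depends on the network through a nonlinear solution map, and a class of sparse networks has no usable tangent space.

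\paragraph{Our contribution}
We establish the plug-in property for reflected and unconstrained diffusion models. Write $\|\cdot\|_{-\gamma}$ for the norm dual to the H\"older norm of order $\gamma$. Our main result states that
\[
\sqrt n\,\|\hat P_n-P_n\|_{-\gamma}\longrightarrow0\quad\text{in probability, whenever } s>d/2 \text{ and }\gamma>d/2 .
\]
On smooth statistics, the generator therefore agrees with its training sample to first order. This is not due to memorisation: for data of full dimension, $\hat P_n$ also converges to $P_0$ in total variation with the minimax exponent. The contributions are as follows.
\begin{itemize}
\item We prove a Donsker theorem for the generated law. It yields efficient estimators and asymptotically exact confidence intervals that use synthetic data only.
\item We cover nonconvex domains, compact manifolds and, in the Ornstein--Uhlenbeck model, data on an unknown submanifold, with $d$ the intrinsic dimension. Conditions (ii) and (iii) above are not needed.
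\item We show that one network, chosen without knowledge of $s$ or $d$, is simultaneously rate optimal up to a factor $n^{o(1)}$ for a scale of metrics that includes the Wasserstein-1 distance when $s\ge1$. For every $s>0$, the error of a sufficiently smooth statistic is at most the \emph{square} of the total variation rate plus $n^{-1/2}$, up to the same factor.
\item We prove a second-order expansion of the generative error with universal constants. It needs no bound on the networks or on the loss, and it holds even if each data point is noised along a single simulated path. The transition density, which is unknown on general domains, then never has to be evaluated.
\end{itemize}

The mechanism can be described briefly. The denoising loss is a negative log-likelihood on path space \cite{songml21,benton24}. A statistic $\phi$ of the output can be written, approximately, as its mean plus a stochastic integral of some field $g$ along the backward path. We show that $\hat P_n\phi-P_n\phi$ is then the derivative of the empirical loss in direction $g$, up to products of small errors. At a penalised minimiser, this derivative is small in every direction that has a short description as a network. Decomposing $g$ into networks of increasing size and decreasing norm gives the result.

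\paragraph{Organisation of the paper}
Section \ref{sec:setting} introduces the noising models, their time reversal and the network class. Section \ref{sec:main} defines the estimator and states the main result, Theorem \ref{theo:main}. Its proof has a statistical part (Sections \ref{subsec:score}--\ref{subsec:chain}) and an approximation part (Section \ref{subsec:approx}), which are combined in Section \ref{subsec:proof}. Limitations are discussed in Section \ref{sec:discussion}. The appendices contain the semigroup estimates and the network constructions.

\paragraph{Notation}
We write $P\phi=\int\phi\,dP$ and $\Hel^2(P,P')=1-\int\sqrt{dP\,dP'}$. The unit ball of the H\"older space $\mathcal C^\gamma(\R^D)$ is $\Phi_\gamma$, where $\mathcal C^1$ consists of the bounded Lipschitz functions, and $\|P-P'\|_{-\gamma}=\sup_{\phi\in\Phi_\gamma}|P\phi-P'\phi|$. The map $\cl_b$ clips a real number to $[-b,b]$. Constants $C$ may change from line to line, and $x\lesssim y$ means $x\le Cy$.

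\section{Theoretical background}\label{sec:setting}
We consider two families of forward processes. In both, $\cX\subset\R^D$ is the state space, $\cA$ is the generator, $\mu$ is its reversible probability measure, and $\Sigma\subset\cX$ is a manifold of dimension $d\ge1$ that carries the data.
\begin{enumerate}
\item[(R)] $\cX=\Sigma$ is a compact connected $C^\infty$ submanifold of $\R^D$ with smooth, possibly empty, boundary. The generator is $\cA=\nabla\cdot f\nabla$ with Neumann boundary condition, where $f$ is smooth and positive, and $\mu$ is the normalised volume. For $d=D$ this is the model of \cite{holk24}, without convexity.
\item[(G)] $\cX=\R^D$, $\cA=\Delta-x\cdot\nabla$, $f=1$ and $\mu$ is the standard Gaussian law. Here $\Sigma$ is an unknown embedded $C^\infty$ submanifold without boundary, and $\Sigma=\R^D$ is allowed.
\end{enumerate}
Let $(Q_t)$ be the semigroup, $q_t(x,y)$ its symmetric transition density with respect to $\mu$, and $\lambda_1>0$ its spectral gap. Let $a(x)$ be $f(x)$ times the orthogonal projection onto the tangent space of $\cX$, and put $\cE(u)=\int\nabla u^\top a\nabla u\,d\mu$. Our assumption on the data is the following.
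\begin{enumerate}
\item[($\mathcal H$)] $P_0$ has a density $p_0$ with respect to the volume measure of $\Sigma$, supported in a compact set $\Sigma_0\subset\Sigma$, and $\|p_0\|_\infty+\|\sqrt{p_0}\|_{H^s(\Sigma)}\le L$ for some real $s>0$.
\end{enumerate}
Every bounded density in $H^s$ that is bounded away from zero on a compact $\Sigma$ satisfies $(\mathcal H)$. This includes the densities of \cite{holk24}. For $t>0$, let $p_t=\int q_t(y,\cdot)P_0(dy)$ be the $\mu$-density of the forward marginal and $\sco^\circ(x,t)=\nabla\log p_t(x)$ the score. In model (G), $\sco^\circ(x,t)-x$ is the usual Lebesgue score.

\paragraph{Time reversal and path space likelihood}
Fix $0<\uT<\oT$. Let $\bR$, $\bP$ and $\bP^x$ be the laws of $(X_t)_{t\in[\uT,\oT]}$ when the forward process starts at time zero from $\mu$, $P_0$ and $x$, respectively. Then $\bP=p_\uT(X_\uT)\bR$. Under $\bR$, the reversed process $Y_u=X_{\oT-u}$ is again an $\cA$-diffusion. Its martingale part $N$ has quadratic variation $2a(Y_u)\,du$. All martingales below refer to the filtration of $Y$. For fields $g,g'\colon\cX\times[\uT,\oT]\to\R^D$, define
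\[
I(g)=\int_0^{\oT-\uT}g(Y_u,\oT-u)\cdot dN_u,\qquad
\langle g,g'\rangle=2\int_\uT^\oT(g^\top ag')(X_t,t)\,dt ,
\]
and
\[
\langle g\rangle=\langle g,g\rangle,\qquad \|g\|^2=\bP\langle g\rangle,\qquad [g]=2\int_\uT^\oT\sup_x\,(g^\top ag)(x,t)\,dt .
\]
Thus $\langle g\rangle\le[g]$ on every path. For a bounded field $\sco$, put
\[
\ell(\sco)=I(\sco)-\tfrac12\langle\sco\rangle,\qquad \bP^\sco=e^{\ell(\sco)}\bR .
\]
By Girsanov's theorem, under $\bP^\sco$ the process $Y$ starts from $\mu$ and has generator $\cA+2(a\sco)\cdot\nabla$, with normal reflection in model (R). This is the generative process driven by $\sco$, and its output is $X_\uT$.

If $\rho$ is a positive solution of $\partial_t\rho=\cA\rho$, including the boundary condition, It\^o's formula gives
\begin{equation}\label{eq:ito}
\log\rho_\uT(X_\uT)-\log\rho_\oT(X_\oT)=\ell(\nabla\log\rho).
\end{equation}
Take $\rho=p$. Girsanov's theorem then shows that
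\[
M(g)=I(g)-\langle\sco^\circ,g\rangle
\]
is the terminal value of a continuous $\bP$-martingale that starts at zero and has bracket $\langle g\rangle$. In particular $\bP M(g)^2=\|g\|^2$. Moreover,
\begin{gather}
\ell(\sco)-\ell(\sco^\circ)=M(\sco-\sco^\circ)-\tfrac12\langle\sco-\sco^\circ\rangle,\label{eq:quad}\\
\bP\big(\log p_\uT(X_\uT)-\ell(\sco)\big)=\KL(p_\oT\mu\,\|\,\mu)+\tfrac12\|\sco-\sco^\circ\|^2.\label{eq:kl}
\end{gather}
The same argument with $\rho_t=q_t(x,\cdot)$ shows that, up to a term not depending on $\sco$,
\begin{equation}\label{eq:dsm}
-\bP^x\ell(\sco)=\int_\uT^\oT\!\!\int_\cX\big|a^{1/2}(y)\big(\sco(y,t)-\nabla_y\log q_t(x,y)\big)\big|^2q_t(x,y)\,\mu(dy)\,dt .
\end{equation}
This is the denoising score matching loss with likelihood weighting. For constant $f$ and $d=D$ it is a constant multiple of the loss in \cite{holk24}.

\paragraph{Neural network classes}
Let $\cN$ be the set of ReLU networks $g\colon\R^{D+1}\to\R^D$ with dyadic weights and biases. The spatial input is clipped to $[-\log n,\log n]^D$, so that each network is a bounded field. Define the description length
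\[
\len(g)=c_0\min S(b+\log S).
\]
The minimum is over integers $S\ge2$ and $b\ge1$ such that $g$ has a realisation with depth, widths and number of nonzero parameters at most $S$, and with parameters in $2^{-b}\Z\cap[-2^b,2^b]$. There are at most $e^{CS(b+\log S)}$ such realisations. We can therefore fix an absolute constant $c_0$ so that
\[
\sum_{g\in\cN}e^{-\len(g)}\le\tfrac18 ,
\]
and so that $|g(0)|$ and the Lipschitz constant of $g$ are at most $e^{\len(g)}$.

The skip connection is linear in fixed bounded features $\psi_1,\dots,\psi_K$. Write $\psi_\theta=\sum_j\theta_j\psi_j$, $k_n=\lceil\log_2n\rceil$ and $m_n=\log n/\log\log n$. We assume:
\begin{enumerate}
\item[($\mathcal F$)] $K=n^{o(1)}$, and for large $n$ and each $g\in\cN$ with $\len(g)\le m_n$ there is $\theta\in2^{-k_n}\Z^K$ with $|\theta|_1\le n^{1/4}$ and $[g-\psi_\theta]\le(\log n)^{-2}$.
\end{enumerate}
One possible choice consists of these at most $e^{m_n}$ networks themselves. When $\oT=(\log n)^2$, another is the positional encoding of the clipped input by vector-valued hat functions on a grid of mesh $e^{-2m_n}$. Indeed, the Lipschitz bound shows that interpolation on this grid has error $O(e^{-m_n})$.

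The hypothesis class $\cS$ consists of all finite sums
\[
\sco=\psi_\theta+\sum_{i}\pm2^{-k^{(i)}}g^{(i)},\qquad\theta\in4^{-k_n}\Z^K,\quad k^{(i)}\in\mathbb N_0,\quad g^{(i)}\in\cN .
\]
By parallelisation, each is one ReLU network plus the skip connection. The penalty $\pi(\sco)$ is the least value of $|\theta|_1+\sum_i(\len(g^{(i)})+k^{(i)})$ over such representations. Then $\cS$ is a countable additive group, and $\pi$ is symmetric and subadditive. Since $\sum_{g,k,\pm}e^{-\len(g)-k}\le1/2$,
\begin{equation}\label{eq:kraft}
\kappa:=\log\sum_{\sco\in\cS}e^{-\pi(\sco)}\le\log2+K\log(1+2\cdot4^{k_n})=n^{o(1)} .
\end{equation}

\section{Efficient generative modelling with diffusions}\label{sec:main}
Let $X_{0,1},\dots,X_{0,n}$ be i.i.d.\ with law $P_0$ and empirical measure $P_n$. Let $\Pi_i$ be either $\bP^{X_{0,i}}$ or the empirical measure of a prescribed number of independent forward paths started at $X_{0,i}$. One path is enough. In both cases the $\Pi_i$ are i.i.d.\ random probability measures with mean $\bP$. Put $\bP_n=n^{-1}\sum_i\Pi_i$ and
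\begin{equation}\label{eq:est}
\hat L_n(\sco)=-\bP_n\ell(\sco),\qquad
\hat\sco\in\argmin_{\sco\in\cS}\Big\{\hat L_n(\sco)+\frac{4\pi(\sco)}n\Big\}.
\end{equation}
By \eqref{eq:dsm}, the first choice of $\Pi_i$ gives the usual empirical denoising loss. We will see that a minimiser exists almost surely, and we take any measurable one. Write $\hat\bP=\bP^{\hat\sco}$ and let $\hat P_n$ be the law of $X_\uT$ under $\hat\bP$. This is the generated law.

\begin{theorem}\label{theo:main}
Consider model (R) or (G), assume $(\mathcal H)$ and $(\mathcal F)$, and let $\uT=n^{-4}$ and $\oT=(\log n)^2$.
\begin{enumerate}[label=(\roman*)]
\item If $s>d/2$, then for every $\gamma>d/2$,
\[
\sqrt n\,\|\hat P_n-P_n\|_{-\gamma}\longrightarrow0\quad\text{in probability},
\]
and $\sqrt n(\hat P_n-P_0)$ converges weakly in $\ell^\infty(\Phi_\gamma)$ to the $P_0$-Brownian bridge.
\item For all $s>0$, $\gamma\ge1/2$ and $\delta>0$,
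\[
\E\|\hat P_n-P_0\|_{-\gamma}\lesssim n^{\delta}\Big(n^{-\frac{s+(s\wedge\gamma)}{2s+d}}+n^{-1/2}\Big).
\]
\item In model (R), and in model (G) with $d=D$, for all $s>0$ and $\delta>0$,
\[
\E\Hel^2(\hat P_n,P_0)\lesssim n^{-\frac{2s}{2s+d}+\delta}.
\]
\end{enumerate}
For fixed $\Sigma$, $\Sigma_0$, $s$ and $L$, the bounds in (ii) and (iii) are uniform in $P_0$.
\end{theorem}

The minimax rate in $\|\cdot\|_{-\gamma}$ is $n^{-(s+\gamma)/(2s+d)}+n^{-1/2}$ up to logarithms, see \cite{liang21,tang23}. The exponent in (ii) is thus optimal whenever $\gamma\le s$ or $s\ge d/2$. In model (R), the case $\gamma=1$ is the Wasserstein-1 distance up to constants. Part (iii) implies the optimal total variation exponent $s/(2s+d)$. Part (i) has the following consequences.

\begin{corollary}\label{cor:inference}
In the setting of Theorem \ref{theo:main}(i), let $\phi\in\mathcal C^\gamma(\R^D)$ and $\sigma^2=\Var_{P_0}(\phi)>0$.
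\begin{enumerate}[label=(\alph*)]
\item Let $\Psi$ be a functional satisfying
\[
\Psi(P)-\Psi(P_0)=(P-P_0)\phi+o(\|P-P_0\|_{-\gamma})+O(\Hel^2(P,P_0)),
\]
where the last term is permitted only in the setting of Theorem \ref{theo:main}(iii). Then $\sqrt n(\Psi(\hat P_n)-\Psi(P_0))$ converges in law to $N(0,\sigma^2)$, and $\Psi(\hat P_n)$ is asymptotically efficient in the model given by $(\mathcal H)$ with $L$ unrestricted.
\item Let $\bar\phi$ and $\hat\sigma^2$ be the sample mean and variance of $\phi$ over $m$ independent draws from $\hat P_n$. As $m,n\to\infty$,
\[
\frac{\bar\phi-P_0\phi}{\hat\sigma\sqrt{1/n+1/m}}\longrightarrow N(0,1)\quad\text{in law}.
\]
\end{enumerate}
\end{corollary}

\begin{remark}\label{rem:hodges}
Part (i) of the theorem is false without the skip connection. Take $K=0$ and $P_0=\mu$ in model (R). Then $\bP e^{\ell(\sco)}=1$, so by Jensen's and Markov's inequalities the event $\hat\sco\ne0$ has probability at most $\sum_{\sco\ne0}e^{-4\pi(\sco)}\le8^{-3}$. Outside this event $\hat P_n=P_0$ exactly, so $\sqrt n(\hat P_n-P_n)\phi$ does not tend to zero for nonconstant $\phi$. This is Hodges' superefficiency phenomenon. Parts (ii) and (iii) remain true for $K=0$, since their proofs use only $K\le n^{o(1)}$.
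\end{remark}

Sections \ref{subsec:score} and \ref{subsec:decomp} use only the martingale properties of $I$ and $M$, the identities \eqref{eq:quad} and \eqref{eq:kl}, and the structure of $(\cS,\pi)$. Their constants are universal. From now on $n\ge3$, and a function $\phi$ on $\cX$ is identified with the path functional $\phi(X_\uT)$.

\subsection{Score matching error}\label{subsec:score}
All our deviation bounds come from one elementary lemma. Its use for penalised likelihoods goes back to \cite{barron91,zhang06}.

\begin{lemma}\label{lem:union}
Let $(F_\iota)$ be countably many $\bP$-integrable functionals with $\bP e^{F_\iota}\le1$, and let $\sum_\iota e^{-c_\iota}\le A$. Then $\xi=\sup_\iota(n\bP_nF_\iota-c_\iota)_+$ satisfies $\E e^\xi\le1+A$.
\end{lemma}
\begin{proof}
By independence and Jensen's inequality, $\E e^{n\bP_nF_\iota}\le(\E\,\Pi_1e^{F_\iota})^n\le1$. Now bound the supremum of the exponentials by their sum.
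\end{proof}

Fix $B\ge1$ and put $b=4B\sqrt{\log n}$. We apply the lemma with weights $\pi(\sco)$ to
\begin{equation}\label{eq:fam1}
\tfrac12M(\sco-\sco^\circ)-\tfrac18\langle\sco-\sco^\circ\rangle,\qquad
\tfrac12\big(\ell(\sco)-\log p_\uT(X_\uT)\big)+\Hel^2(\bP,\bP^\sco),
\end{equation}
and at the same time, with weights $\pi(\sco)+\pi(g)$ and $V=\cl_b\langle\sco-\sco^\circ,g\rangle$, to
\begin{equation}\label{eq:fam2}
\pm\frac{V-\bP V}b-\frac{\bP V^2}{b^2},\qquad\frac{\frac12\bP V^2-V^2}{b^2}.
\end{equation}
Here $\sco$ and $g$ range over $\cS$. The first functional in \eqref{eq:fam1} is the logarithm of an exponential supermartingale. The second is admissible because $(1-y)e^y\le1$. For \eqref{eq:fam2}, use $e^y\le1+y+y^2$ on $[-1,1]$ and $e^{-y}\le1-y/2$ on $[0,1]$. The resulting variable $\xi$ satisfies $\E\xi\le2+2\kappa$. Define
\begin{align*}
\hat\eps^{\,2}&=\Hel^2(\bP,\hat\bP)+\bP_n\langle\hat\sco-\sco^\circ\rangle+\frac{1+\pi(\hat\sco)+\xi}n,\\
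\eps_n^2&=\inf_{\sco\in\cS}\Big\{\|\sco-\sco^\circ\|^2+\frac{\pi(\sco)}n\Big\}+\KL(p_\oT\mu\,\|\,\mu)+\frac{1+\kappa}n .
\end{align*}

\begin{proposition}\label{prop:oracle}
A minimiser in \eqref{eq:est} exists almost surely, and $\E\hat\eps^{\,2}\le C\eps_n^2$.
\end{proposition}
\begin{proof}
By \eqref{eq:quad} and the first family in \eqref{eq:fam1}, every $\sco\in\cS$ satisfies
\begin{equation}\label{eq:basic}
\hat L_n(\sco)+\frac{4\pi(\sco)}n\ge-\bP_n\ell(\sco^\circ)+\tfrac14\bP_n\langle\sco-\sco^\circ\rangle+\frac{2\pi(\sco)-2\xi}n .
\end{equation}
The sublevel sets of $\pi$ are finite, so a minimiser exists. Fix $\sco\in\cS$. Applying \eqref{eq:basic} to $\hat\sco$ and using its optimality gives
\[
\tfrac14\bP_n\langle\hat\sco-\sco^\circ\rangle+\frac{2\pi(\hat\sco)}n\le\bP_n\big(\ell(\sco^\circ)-\ell(\sco)\big)+\frac{4\pi(\sco)+2\xi}n .
\]
The second family in \eqref{eq:fam1} and optimality give in the same way
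\[
\Hel^2(\bP,\hat\bP)\le\tfrac12\bP_n\big(\log p_\uT(X_\uT)-\ell(\sco)\big)+\frac{2\pi(\sco)+\xi}n .
\]
Take expectations, use \eqref{eq:quad} and \eqref{eq:kl}, and minimise over $\sco$.
\end{proof}

\subsection{Error decomposition}\label{subsec:decomp}
We measure how well a field $g$ represents a statistic $\phi$ by
\[
e(\phi,g)=\|\phi-\bP\phi-M(g)\|_{L^2(\bP)}=\inf_{c\in\R}\|\phi-c-M(g)\|_{L^2(\bP)} .
\]
The derivative of the empirical loss at $\hat\sco$ in direction $g$ is the linear functional
\[
\hat L_n'(g)=-\bP_n\big(I(g)-\langle\hat\sco,g\rangle\big).
\]
The next result is the core of the paper. When $e(\phi,g)$ is small, $\bP_nM(g)$ is close to the empirical fluctuation $(\bP_n-\bP)\phi$. The theorem then says that the generator deviates from the sample by $\hat L_n'(g)$ and terms of second order.

\begin{theorem}\label{theo:expansion}
Almost surely, for all measurable $\phi$ with $\|\phi\|_\infty\le B$ and all $g\in\cS$ with $[g]\le B^2$,
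\[
\big|\hat P_n\phi-\bP\phi-\bP_nM(g)-\hat L_n'(g)\big|\le C\Big(\hat\eps\,e(\phi,g)+b\,\hat\eps^{\,2}+\frac{b\,\pi(g)}n\Big).
\]
\end{theorem}
\begin{proof}
Throughout, $\hat\sco$ is held fixed when integrating over paths. Put
\[
z=\hat\eps^{\,2}+\frac{\pi(g)}n,\qquad Z=\langle\hat\sco-\sco^\circ,g\rangle,\qquad V=\cl_bZ,\qquad r=\phi-\bP\phi-M(g).
\]
Then $z\ge1/n$ and $\bP_nZ=\bP_nM(g)+\hat L_n'(g)$. By Cauchy--Schwarz, $\bP_nZ^2\le B^2\hat\eps^{\,2}$. The family \eqref{eq:fam2} gives
\[
\bP V^2\le2\bP_nV^2+2b^2z,\qquad|(\bP_n-\bP)V|\le\bP V^2/b+bz .
\]
Since $|Z-V|\le Z^2/b$, it follows that
\begin{equation}\label{eq:V}
\bP V^2\le4b^2z,\qquad|\bP V-\bP_nZ|\le6bz .
\end{equation}

Next consider
\[
F=r+Z=\phi-\bP\phi-\big(I(g)-\langle\hat\sco,g\rangle\big).
\]
The last bracket is the terminal value of a $\hat\bP$-martingale with quadratic variation at most $B^2$. Hence $\hat\bP F=\hat P_n\phi-\bP\phi$. A continuous martingale with quadratic variation at most $B^2$ exceeds $y$ in absolute value with probability at most $2e^{-y^2/(2B^2)}$. We apply this under $\hat\bP$ to $F$ and under $\bP$ to $r$. As $b-2B\ge2B\sqrt{\log n}$, we get
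\begin{equation}\label{eq:tails}
\hat\bP(|F|-b)_+\le Bn^{-2},\qquad\bP(|r|-b)_+\le Bn^{-2},\qquad\bP(|r|>b)\le2n^{-2}.
\end{equation}
Let $\bar F=\cl_{2b}F$. By \eqref{eq:tails},
\begin{equation}\label{eq:A}
|\hat P_n\phi-\bP\phi-\hat\bP\bar F|\le Bn^{-2}.
\end{equation}
The difference $\bar F-r-V$ vanishes on $\{|r|\le b,\ |Z|\le b\}$ and is bounded by $4b+(|r|-b)_+$ elsewhere. Moreover, $\bP r=0$ and $\bP(|Z|>b)\le\bP V^2/b^2\le4z$. Therefore
\begin{equation}\label{eq:B}
|\bP\bar F-\bP V|\le Cbz .
\end{equation}

It remains to change the measure. Let $u$ and $\hat u$ be the square roots of the densities of $\bP$ and $\hat\bP$ with respect to $\bR$. From $|\hat u^2-u^2|\le2u|\hat u-u|+(\hat u-u)^2$ we obtain
\[
|(\hat\bP-\bP)\bar F|\le2\sqrt2\,\Hel(\bP,\hat\bP)\,\|\bar F\|_{L^2(\bP)}+4b\Hel^2(\bP,\hat\bP).
\]
Since $|\bar F|\le|r|+2|V|$, the norm on the right is at most $e(\phi,g)+4b\sqrt z$. The right-hand side is thus at most $C(\hat\eps\,e(\phi,g)+bz)$. Combine this with \eqref{eq:V}, \eqref{eq:A} and \eqref{eq:B}.
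\end{proof}

The group structure of $\cS$ takes the place of a tangent space.

\begin{lemma}\label{lem:stat}
If $k\in\mathbb N_0$ and $2^{-k}g\in\cS$, then
\[
|\hat L_n'(g)|\le2^{-k-1}\bP_n\langle g\rangle+\frac{2^{k+2}\pi(2^{-k}g)}n .
\]
\end{lemma}
\begin{proof}
For $\tau=\pm2^{-k}$, optimality of $\hat\sco$ and subadditivity of $\pi$ give
\[
\tau\hat L_n'(g)+\tfrac{\tau^2}2\bP_n\langle g\rangle=\hat L_n(\hat\sco+\tau g)-\hat L_n(\hat\sco)\ge-4\pi(2^{-k}g)/n .\qedhere
\]
\end{proof}

\subsection{From stationarity to efficiency}\label{subsec:chain}
We now chain these bounds over networks of increasing length. The result involves neither smoothness nor dimension. It requires only one rate for the score and one for the statistics.

\begin{theorem}\label{theo:chain}
Let $\Phi$ be a class of functions bounded by one. Let $\alpha\in(0,1/2)$, $\beta>0$ and $1\le B=n^{o(1)}$. Suppose that $\eps_n\le C_0n^{-\alpha}$. Suppose also that, for all $\phi\in\Phi$ and $\len(0)\le m\le n^{1-2\alpha}$, there is $g\in\cN$ with
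\begin{equation}\label{eq:repr}
\len(g)\le m,\qquad[g]\le B^2,\qquad e(\phi,g)\le C_0m^{-\beta}.
\end{equation}
Then the following hold.
\begin{enumerate}[label=(\alph*)]
\item $\E\sup_{\phi\in\Phi}|\hat P_n\phi-\bP\phi|\le n^{o(1)}\big(n^{-1/2}+n^{-\alpha-\beta(1-2\alpha)}+n^{-2\alpha}\big)$.
\item If $\alpha>1/4$, $\beta>1/2$ and $(\mathcal F)$ holds, there is a sequence $\varrho_n\to0$ such that
\[
\sup_{\phi\in\Phi}|\hat P_n\phi-\bP_n\phi|\le o_{\mathbb P}(n^{-1/2})+\sup_{\substack{\phi,\phi'\in\Phi\\ \Var_\bP(\phi-\phi')\le4\varrho_n^2}}|(\bP_n-\bP)(\phi-\phi')| .
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Let $j_*=\lceil\log_2\len(0)\rceil$ and $J=\lfloor\log_2n^{1-2\alpha}\rfloor$. For $\phi\in\Phi$ and $j_*<j\le J$, choose $g_j=g_j^\phi$ as in \eqref{eq:repr} with $m=2^j$, and put $g_{j_*}=0$. The increments $\Delta_j=g_j-g_{j-1}$ satisfy
\[
[\Delta_j]\le4B^2,\qquad\|\Delta_j\|\le e(\phi,g_j)+e(\phi,g_{j-1})\lesssim2^{-j\beta}.
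\]
Let $k\in\mathbb N_0$ and $\Delta=g-g'$, where $g,g'\in\cN$ and $[g],[g']\le B^2$. Apply Lemma \ref{lem:union}, with weights $\len(g)+\len(g')+k$, to
\[
\pm2^{-k}M(\Delta)-2^{-2k-1}\langle\Delta\rangle,\qquad\frac{\langle\Delta\rangle-2\|\Delta\|^2}{4B^2}.
\]
The second functional is admissible because $e^y\le1+2y$ on $[0,1]$. We obtain a variable $\xi'$ with $\E e^{\xi'}\le C$. Put
\[
\Lambda_j=2^j+\log n+\xi',\qquad v_j=4^{-j\beta}+B^2\Lambda_j/n .
\]
Then $\bP_n\langle\Delta_j\rangle\lesssim v_j$. For $0\le k\lesssim\log n$ we also have $\pi(2^{-k}\Delta_j)\lesssim\Lambda_j$. Together with Lemma \ref{lem:stat}, this gives
\[
|\bP_nM(\Delta_j)|+|\hat L_n'(\Delta_j)|\lesssim2^{-k}v_j+2^k\Lambda_j/n,
\]
simultaneously for all $\phi$, $j$ and such $k$. Choose $2^k\asymp(nv_j/\Lambda_j)^{1/2}$, which lies between $1$ and $\sqrt n+B$. The bound becomes $2^{-j\beta}(\Lambda_j/n)^{1/2}+B\Lambda_j/n$. Apply Theorem \ref{theo:expansion} to $g_J$ and telescope. For every $i\in\{j_*,\dots,J\}$, we find
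\begin{equation}\label{eq:chain}
\sup_{\phi\in\Phi}\big|\hat P_n\phi-\bP\phi-\bP_nM(g_i)-\hat L_n'(g_i)\big|\lesssim\mathcal R_i,
\end{equation}
where
\[
\mathcal R_i=\sum_{i<j\le J}\Big(2^{-j\beta}\sqrt{\frac{\Lambda_j}n}+\frac{B\Lambda_j}n\Big)+\hat\eps\,2^{-J\beta}+b\Big(\hat\eps^{\,2}+\frac{2^J}n\Big).
\]
By Proposition \ref{prop:oracle},
\begin{equation}\label{eq:ER}
\E\mathcal R_i\lesssim n^{-1/2}\sum_{i<j\le J}2^{-j\beta}\big(2^{j/2}+\sqrt{\log n}\big)+n^{-1/2}2^{J(1/2-\beta)}+n^{-2\alpha+o(1)} .
\end{equation}
Since $n^{-1/2}2^{J(1/2-\beta)}\asymp n^{-\alpha-\beta(1-2\alpha)}$, the choice $i=j_*$ proves (a).

For (b), take $i=\lfloor\log_2m_n\rfloor$ and $\varrho_n=C_02^{-i\beta}\asymp m_n^{-\beta}$. Then \eqref{eq:ER} yields
\[
\sqrt n\,\E\mathcal R_i\lesssim m_n^{1/2-\beta}+m_n^{-\beta}\sqrt{\log n}+n^{1/2-2\alpha+o(1)}\longrightarrow0 .
\]
It remains to treat the two terms in \eqref{eq:chain} that involve $g_i$.

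Let $\theta$ be the vector that $(\mathcal F)$ provides for $g_i$, so that $[\psi_\theta]\lesssim B^2$. Lemma \ref{lem:stat} with $k=k_n$ gives
\[
|\hat L_n'(\psi_\theta)|\lesssim(B^2+|\theta|_1)/n\lesssim n^{-3/4}.
\]
With $2^k\asymp\sqrt n(\log n)^{-3/2}$, the same lemma gives
\[
|\hat L_n'(g_i-\psi_\theta)|\lesssim\frac{2^{-k}}{(\log n)^2}+\frac{2^k(m_n+k)+|\theta|_1}n\lesssim\frac1{\sqrt{n\log n}} .
\]
Hence $\hat L_n'(g_i)=o(n^{-1/2})$ uniformly in $\phi$.

At most $e^{m_n}$ networks $g$ occur as $g_i^\phi$. For each of them, fix one $\phi_g\in\Phi$ with $g_i^{\phi_g}=g$. Put $r_g=\phi_g-\bP\phi_g-M(g)$ and $\bar r_g=\cl_br_g$. We have $\bP r_g=0$ and $\bP r_g^2\le\varrho_n^2$. For large $n$, the number $\lambda=(m_n/n)^{1/2}/\varrho_n$ is at most $1/b$. Lemma \ref{lem:union} therefore applies to $\pm\lambda(\bar r_g-\bP\bar r_g)-\lambda^2\varrho_n^2$ with weights $m_n$. Using \eqref{eq:tails} for the clipping error, we get
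\[
\E\max_g|\bP_nr_g|\lesssim\lambda\varrho_n^2+\frac{m_n}{n\lambda}+\frac{e^{m_n}B}{n^2}\lesssim\frac{m_n^{1/2-\beta}}{\sqrt n}+\frac1n=o(n^{-1/2}).
\]
For $g=g_i^\phi$, we conclude from \eqref{eq:chain} that, uniformly in $\phi$,
\[
\hat P_n\phi-\bP\phi=(\bP_n-\bP)\phi_g+o_{\mathbb P}(n^{-1/2}).
\]
Finally, $\Var_\bP(\phi-\phi_g)^{1/2}\le e(\phi,g)+e(\phi_g,g)\le2\varrho_n$. This proves (b).
\end{proof}

\subsection{Bounding the approximation error}\label{subsec:approx}
We now verify the two hypotheses of Theorem \ref{theo:chain}. In this section $\uT$ and $\oT$ are as in Theorem \ref{theo:main}, $n$ is large, and $h$ is a spatial scale with $n^{-2/(2s+d)}\le h\le h_0$ for a small constant $h_0$. Constants do not depend on $n$, $h$, $\phi$ or $P_0$.

\begin{proposition}\label{prop:approx}
Assume $(\mathcal H)$ and let $\gamma,\delta>0$.
\begin{enumerate}[label=(\alph*)]
\item For $h=n^{-1/(2s+d)}$ there is $g\in\cN$ with $\len(g)\lesssim h^{-d-\delta}$ and $\|g-\sco^\circ\|^2\lesssim h^{2s}\log(1/h)$.
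\item For every $h$ as above and every $\phi\in\Phi_\gamma$ there is $g\in\cN$ with
\[
\len(g)\lesssim h^{-d-\delta},\qquad[g]\lesssim\log^3(1/h),\qquad e(\phi,g)\lesssim h^\gamma+h^s\log^2(1/h).
\]
\end{enumerate}
\end{proposition}

The strategy has three steps.
\begin{enumerate}
\item Replace $p_0$ and $\phi$ by functions that are smooth at scale $h$. This gives explicit fields for the score and for $\phi$, both built from ratios of solutions to the heat equation.
\item Approximate these solutions by networks to arbitrary polynomial accuracy. The high accuracy makes a lower bound on $p_0$ unnecessary.
\item Divide, round and clip.
\end{enumerate}

\paragraph{Step 1: Regularisation}
Call a function $w$ on $\Sigma$ \emph{$h$-regular} if it is supported in a fixed compact set and $\|w\|_{C^k}\le c_kh^{-k}$ for all $k\ge0$. For $t>0$, write $w_t=\int_\Sigma q_t(y,\cdot)w(y)\vol(dy)$.

There is an $h$-regular $u$ with $\|u-\sqrt{p_0}\|_{L^2(\Sigma)}\lesssim h^s$. To construct it, work in charts, apply Stein's extension operator at the boundary, and convolve with a smooth compactly supported kernel of order greater than $s$. Fix a smooth compactly supported $\chi\colon\Sigma\to[0,1]$ that equals one on $\Sigma_0$, and set
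\[
w=u^2+h^{2s}\chi^2,\qquad\rho_t=w_t+h^{4s},\qquad T_h=\big\lceil1+5s\lambda_1^{-1}\log(1/h)\big\rceil .
\]
Then $w$ is $h$-regular, $p_0\le Lh^{-2s}w$, and $T_h\le\oT$. Let $\bar P$ be the normalisation of the measure $w\vol+h^{4s}\mu$. Its forward marginals have densities proportional to $\rho_t$.

By Lemma \ref{lem:heat}(a), $h^{4s}\le\rho_t\lesssim(t\wedge1)^{-D/2}$. Apply Lemma \ref{lem:heat}(b) over a time interval of length $(t\wedge1)/2$. For every fixed $R$, this gives
\begin{equation}\label{eq:gradrho}
|\nabla\log\rho_t|\lesssim\log(1/h)\,(t\wedge1)^{-1/2},\qquad t\ge h^R .
\end{equation}

\begin{lemma}\label{lem:score}
We have $\Hel^2(P_0,\bar P)\lesssim h^{2s}$ and
\[
\|\nabla\log\rho-\sco^\circ\|^2\lesssim h^{2s}\log(1/h),\qquad\|\mathbf 1_{\{t>T_h\}}\nabla\log\rho\|^2\lesssim h^{2s}.
\]
\end{lemma}
\begin{proof}
The first claim follows from $|\sqrt w-\sqrt{p_0}|\le|u-\sqrt{p_0}|+h^s\chi$. Indeed, adding $h^{4s}\mu$ moves the root density by at most $h^{2s}$ in $L^2$, and normalising at most doubles its distance to $\sqrt{p_0}$.

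Next, $dP_0/d\bar P\lesssim h^{-2s}$ and $y\log y-y+1\le C(1+\log_+y)(\sqrt y-1)^2$. Hence $\KL(P_0\|\bar P)\lesssim h^{2s}\log(1/h)$. By \eqref{eq:ito} and \eqref{eq:quad}, the quantity $\frac12\|\nabla\log\rho-\sco^\circ\|^2$ equals the relative entropy between the two forward marginals at time $\uT$ minus that at time $\oT$. It is therefore at most $\KL(P_0\|\bar P)$. Comparisons of this kind are also used in \cite{gao26}.

Finally, $p_t$ is bounded for $t\ge1$, so the last norm is at most a constant times
\[
h^{-8s}\int_{T_h}^\infty\cE(\rho_t)\,dt\le h^{-8s}\Var_\mu(\rho_{T_h})\lesssim h^{-8s}e^{-2\lambda_1(T_h-1)}\le h^{2s}.\qedhere
\]
\end{proof}

For $\phi\in\Phi_\gamma$, convolution in $\R^D$ gives $\phi_h$ with $\|\phi-\phi_h\|_\infty\lesssim h^\gamma$ and $\|\phi_h\|_{C^k}\le c_kh^{-k}$. Let $t_0$ be the power of two in $[h^{4s+2},2h^{4s+2})$. The lower bound on $h$ ensures that $t_0\ge\uT$. Define
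\[
v_t=(\phi_hw)_t,\qquad U_t=v_t/\rho_t,\qquad G=\mathbf 1_{[t_0,T_h]}(t)\,\nabla U_t .
\]

\begin{lemma}\label{lem:repr}
We have $|G|\lesssim\log(1/h)(t\wedge1)^{-1/2}$ and $e(\phi,G)\lesssim h^\gamma+h^s\log^2(1/h)$.
\end{lemma}
\begin{proof}
Let $c$ be a constant with $\|\phi_h\|_\infty\le c$. Then $\tilde v=v+2c\rho$ solves the heat equation and lies between $c\rho$ and $3c\rho$. It therefore satisfies \eqref{eq:gradrho} as well. The first claim follows from
\[
\nabla U=(U+2c)(\nabla\log\tilde v-\nabla\log\rho).
\]
In particular, $[G]\lesssim\log^3(1/h)$.

The ratio $U$ solves $\partial_tU=\cA U+2(a\nabla\log\rho)\cdot\nabla U$, with the Neumann condition in model (R). It\^o's formula in reversed time gives
\begin{equation}\label{eq:itoU}
U_{t_0}(X_{t_0})-U_{T_h}(X_{T_h})=I(G)-\langle\nabla\log\rho,G\rangle=M(G)+\langle\sco^\circ-\nabla\log\rho,G\rangle .
\end{equation}
By Lemma \ref{lem:score}, the $L^2(\bP)$ norm of the last term is at most
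\[
[G]^{1/2}\|\sco^\circ-\nabla\log\rho\|\lesssim h^s\log^2(1/h).
\]

Let $c'=\mu v_1/\mu\rho_1$. Then $v_t-c'\rho_t$ is a centred solution of the heat equation and is bounded at $t=1$. Hence
\[
\|U_{T_h}(X_{T_h})-c'\|_{L^2(\bP)}\lesssim h^{-4s}e^{-\lambda_1(T_h-1)}\le h^s .
\]

To treat $U_{t_0}$, extend $\bP$ to paths on $[0,\oT]$. Let $\mathbf W$ be the forward path measure with initial measure $w\vol$, so that $\bP\le Lh^{-2s}\mathbf W$. Under $\mathbf W$, the conditional mean of $\phi_h(X_0)$ given $X_{t_0}$ is $(v_{t_0}/w_{t_0})(X_{t_0})$. It predicts $\phi_h(X_0)$ at least as well as $\phi_h(X_{t_0})$ does. By Lemma \ref{lem:heat}(a) and $\uT\le t_0$,
\[
\|\phi_h(X_\uT)-(v_{t_0}/w_{t_0})(X_{t_0})\|_{L^2(\mathbf W)}\lesssim\sqrt{t_0}/h\lesssim h^{2s}.
\]
Furthermore $|v_{t_0}/w_{t_0}-U_{t_0}|\le c\,h^{4s}/\rho_{t_0}$, and $\int h^{8s}\rho_{t_0}^{-2}w_{t_0}\,d\mu\le h^{4s}$. Changing the measure from $\mathbf W$ to $\bP$ yields
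\[
\|\phi(X_\uT)-U_{t_0}(X_{t_0})\|_{L^2(\bP)}\lesssim h^\gamma+h^s .
\]
Insert these three bounds into \eqref{eq:itoU}.
\end{proof}

\paragraph{Step 2: Network approximation of the heat flow}
We say that a family of maps indexed by $h$ has \emph{cost $\vartheta$} on given sets if, for all $R,\delta>0$, the maps are uniformly within $h^R$ of real-valued ReLU networks with the following size. The depth is $O(\log(1/h))$, the widths and the number of nonzero parameters are $O(h^{-\vartheta-\delta})$, and the parameters are bounded by $h^{-C}$. The constants may depend on $R$ and $\delta$. The next lemma is proved in Appendix \ref{app:neural}.

\begin{lemma}\label{lem:flow}
For every $R\ge1$ there are sets $\cX_h\subset\cX$ with $\mu(\cX\setminus\cX_h)\lesssim h^R$ and $\sup_{\cX_h}|x|^2\lesssim\log(1/h)$ such that the following holds. For $h$-regular $w$, the map $(x,t)\mapsto(w_t(x),\nabla w_t(x))$ has cost $d$ on $\cX_h\times[h^R,R\log(1/h)]$.
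\end{lemma}

\paragraph{Step 3: Putting things together}
\begin{proof}[Proof of Proposition \ref{prop:approx}]
For (b), let $t_0$ and $G$ be as above. For (a), let $t_0$ be the power of two in $(\uT/2,\uT]$ and let $G=\mathbf 1_{[t_0,T_h]}\nabla\log\rho$. In both cases $t_0$ is at least a fixed power of $h$, and $|G|\lesssim\log(1/h)(t\wedge1)^{-1/2}$. We have $e(\phi,g)\le e(\phi,G)+\|g-G\|$. By Lemmas \ref{lem:score} and \ref{lem:repr}, it therefore suffices to find $g\in\cN$ with
\[
\len(g)\lesssim h^{-d-\delta},\qquad[g]\lesssim\log^3(1/h),\qquad\|g-G\|\lesssim h^s .
\]

Take $R$ large. On $\cX_h\times[t_0,T_h]$, the field $G$ is a polynomial in $v$, $\nabla v$, $\nabla\rho$ and $1/\rho$, all of which are bounded by a power of $1/h$. By Lemma \ref{lem:flow} and the rules in Appendix \ref{app:neural}, it has cost $d$. The input clipping is inactive on $\cX_h$. Choose a network that approximates $G$ within $h^R$ and has $O(h^{-d-\delta/2})$ parameters. Its depth is $O(\log(1/h))$, and its parameters and widths are polynomial in $1/h$. Rounding the parameters to $O(\log^2(1/h))$ binary digits therefore changes its output on this set by at most $h^R$. Call the rounded network $\tilde g$.

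Let $\epsilon\asymp h^R$ be a power of two. Let $\omega(t)$ be the piecewise linear function with the following properties. Its breakpoints are $t_0-\epsilon$, the powers of two in $[t_0,1]$, $T_h$ and $T_h+\epsilon$. It vanishes outside $(t_0-\epsilon,T_h+\epsilon)$. At the inner breakpoints it takes the values $\lceil C\log(1/h)(t\wedge1)^{-1/2}\rceil$, with $C$ so large that $|G|\le\omega$. Its coefficients are dyadic, so it is exactly a network of polylogarithmic length.

Define $g$ by clipping each coordinate of $\tilde g$ to $[-\omega(t),\omega(t)]$. Then $g\in\cN$, $\len(g)\lesssim h^{-d-\delta}$, and $[g]\lesssim\int\omega^2\,dt\lesssim\log^3(1/h)$. Clipping does not increase the error on $\cX_h\times[t_0,T_h]$, and elsewhere $|g-G|\lesssim\omega$. Since $p_t\lesssim t_0^{-D/2}$ for $t\ge t_0$,
\[
\|g-G\|^2\lesssim h^{2R}T_h+t_0^{-D/2}h^R\log^3(1/h)+\epsilon\,t_0^{-1}\log^2(1/h).
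\]
The right-hand side is $O(h^{2s})$ if $R$ is large enough.
\end{proof}

\subsection{Proof of the main result}\label{subsec:proof}
\begin{proof}[Proof of Theorem \ref{theo:main}]
By Lemma \ref{lem:heat}(a),
\[
\KL(p_\oT\mu\,\|\,\mu)\le\Var_\mu(p_\oT)\lesssim e^{-2\lambda_1(\oT-1)}\lesssim1/n .
\]
Together with \eqref{eq:kraft} and Proposition \ref{prop:approx}(a), this gives $\eps_n\lesssim n^{-\alpha}$ for every $\alpha<s/(2s+d)$. Take $\alpha$ so close to this bound that $(1-2\alpha)/d\le2/(2s+d)$, and let $0<\beta<(s\wedge\gamma)/d$.

For $m\le n^{1-2\alpha}$, apply Proposition \ref{prop:approx}(b) with $h=(m/C)^{-1/(d+\delta)}$ and $\delta$ small. This scale is at least $n^{-2/(2s+d)}$. If it exceeds $h_0$, then $m$ is bounded and we take $g=0$. Thus \eqref{eq:repr} holds for $\Phi=\Phi_\gamma$ with $B^2=C(\log n)^3$.

For $\gamma\ge1/2$, Lemma \ref{lem:heat}(a) controls the effect of early stopping:
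\begin{equation}\label{eq:stop}
\sup_{\phi\in\Phi_\gamma}|\bP\phi-P_0\phi|+\E\sup_{\phi\in\Phi_\gamma}|\bP_n\phi-P_n\phi|\lesssim\E|X_\uT-X_0|^{1/2}\lesssim\uT^{1/4}=1/n .
\end{equation}
Part (ii) now follows from Theorem \ref{theo:chain}(a) by letting $\alpha$ and $\beta$ approach their upper bounds.

For (i), we can choose $\alpha>1/4$ and $\beta>1/2$. Apply Theorem \ref{theo:chain}(b). By \eqref{eq:stop}, the measures $\bP_n$ and $\bP$ may be replaced there by $P_n$ and $P_0$, and the variances change by $O(1/n)$. The restrictions of $\Phi_\gamma$ to $\Sigma_0$ have metric entropy $O(\eta^{-d/\gamma})$ at uniform radius $\eta$, by \cite[Theorem 2.7.1]{vdvw96} in charts. As $\gamma>d/2$, the class is $P_0$-Donsker. Asymptotic equicontinuity of the empirical process then shows that the remaining supremum is $o_{\mathbb P}(n^{-1/2})$. This proves the first claim of (i). The second follows from the Donsker theorem for $P_n$.

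For (iii), Proposition \ref{prop:oracle} gives $\E\Hel^2(\hat P_n,p_\uT\mu)\lesssim n^{-2\alpha}$. Take $h=n^{-1/(2s+d)}$. In the full-dimensional case, $\bar P$ has a $\mu$-density $\bar p$ with $\cE(\bar p)\lesssim h^{-2}$. By the spectral theorem,
\[
\|Q_\uT\bar p-\bar p\|_{L^2(\mu)}\le\big(\uT\,\cE(\bar p)\big)^{1/2}\lesssim1/n .
\]
The Hellinger distance contracts under $Q_\uT$, and its square is at most the total variation distance. By Lemma \ref{lem:score},
\[
\Hel(p_\uT\mu,P_0)\le2\Hel(P_0,\bar P)+Cn^{-1/2}\lesssim h^s .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inference}]
Part (i) of the theorem gives $\|\hat P_n-P_0\|_{-\gamma}=O_{\mathbb P}(n^{-1/2})$. Where part (iii) applies, it gives $\Hel^2(\hat P_n,P_0)=o_{\mathbb P}(n^{-1/2})$. Hence
\[
\Psi(\hat P_n)-\Psi(P_0)=(P_n-P_0)\phi+o_{\mathbb P}(n^{-1/2}).
\]
The model contains the paths $(1+\tau\psi)p_0$ for smooth centred $\psi$ and small $\tau$. Its tangent set is therefore dense in the centred functions of $L^2(P_0)$, and $\phi-P_0\phi$ is the efficient influence function. Asymptotic linearity with this influence function implies efficiency \cite[Lemma 25.23]{vdv98}. This proves (a).

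For (b), note that $\phi^2\in\mathcal C^\gamma(\R^D)$. Hence $\Var_{\hat P_n}(\phi)$ and $\hat\sigma^2$ converge to $\sigma^2$ in probability. Since $\phi$ is bounded, Lindeberg's theorem shows that the conditional law of $\sqrt m(\bar\phi-\hat P_n\phi)$ given $\hat P_n$ tends to $N(0,\sigma^2)$ in probability. This variable and $\sqrt n(\hat P_n\phi-P_0\phi)$ thus converge jointly to independent $N(0,\sigma^2)$ variables. The claim follows.
\end{proof}

\section{Discussion}\label{sec:discussion}
Theorem \ref{theo:main} shows that the slow rates known for diffusion models do not carry over to smooth statistics. In the regime $s>d/2$ studied in \cite{holk24}, these statistics are estimated as well as by the training sample, down to the asymptotic variance. No statistic has to be specified before training. The reason is the first-order optimality of the trained network, which an analysis through the score error and Pinsker's inequality does not use. The same mechanism removes the need for separate networks on different time windows in Wasserstein bounds.

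The hypotheses of part (i) do not all have the same status. The threshold $d/2$ for $\gamma$ cannot be lowered, because the minimax rate is slower than $n^{-1/2}$ below it. The skip connection cannot simply be dropped, by Remark \ref{rem:hodges}. The condition $s>d/2$ ensures that $\eps_n^2=o(n^{-1/2})$. It also appears for maximum likelihood estimators \cite{nickl07}, but we do not know whether it is necessary here. By Theorem \ref{theo:chain}, it can be replaced by any structural assumption that gives $\alpha>1/4$ and $\beta>1/2$.

Parts (ii) and (iii) trade sharpness in lower-order factors for generality and adaptivity. They lose a factor $n^\delta$, whereas tuned estimators in total variation lose at most logarithms \cite{holk24,dou24}. When $s<\gamma\wedge(d/2)$, our exponent is not the minimax one. The constants in Section \ref{subsec:approx} depend on the ambient dimension and on the geometry, and the manifolds are assumed to be infinitely smooth.

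Finally, our results concern an exact minimiser of the penalised loss and the continuous-time sampler. We say nothing about the cost of the optimisation. A discretised sampler inherits part (i) if its error in $\|\cdot\|_{-\gamma}$ is $o(n^{-1/2})$. Other time weightings of the loss, and the jump processes allowed in denoising Markov models \cite{benton24}, would require a new version of Theorem \ref{theo:expansion}.

\appendix
\section{Estimates for the noising semigroup}\label{app:heat}
\begin{lemma}\label{lem:heat}
In models (R) and (G), the following hold.
\begin{enumerate}[label=(\alph*)]
\item For $y$ in a fixed compact subset of $\cX$, $q_t(y,\cdot)\lesssim(t\wedge1)^{-D/2}$ and, for $t\le1$, $\E[|X_t-y|^2\mid X_0=y]\lesssim t$. Moreover, $\Var_\mu(Q_tu)\le e^{-2\lambda_1t}\Var_\mu(u)$.
\item If $0<\inf u\le\sup u<\infty$ and $0<t\le1$, then
\[
|\nabla\log Q_tu|\lesssim t^{-1/2}(1+\Lambda),\qquad\Lambda=\log(\sup u/\inf u).
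\]
\end{enumerate}
In model (R), we also have:
\begin{enumerate}[label=(\alph*),resume]
\item If $Z$ is a smooth vector field tangent to $\partial\cX$ and $k\ge0$, then all smooth $w$ satisfy
\[
\sup_{t>0}\|Z^kQ_tw\|_{L^2(\mu)}\le C_k\|w\|_{C^k}.
\]
No boundary condition is required of $w$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) In model (R), the first two claims follow from the Gaussian bound $q_t(y,x)\le Ct^{-d/2}e^{-|x-y|^2/(Ct)}$ for $t\le1$, see \cite[Theorem 3.2.9]{davies89} and \cite{wang97}. In model (G), they follow from Mehler's formula
\begin{equation}\label{eq:mehler}
q_t(y,x)=q_t(x,y)=\sigma_t^{-D}\exp\Big(\frac{|x|^2}2-\frac{|x-e^{-t}y|^2}{2\sigma_t^2}\Big),\qquad\sigma_t^2=1-e^{-2t}.
\end{equation}
The last claim is the definition of the spectral gap.

(b) In model (G), $\sqrt{e^{2t}-1}\,\nabla\log Q_tu(x)$ is the mean of the law with density $u(e^{-t}x+\sigma_t\,\cdot)/Q_tu(x)$ with respect to $\mu$. The squared norm of this mean is at most twice the relative entropy of that law with respect to $\mu$, hence at most $2\Lambda$.

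In model (R), we use the maximum principle as in \cite{hamilton93}, with a weight for the nonconvex boundary as in \cite{wang97}. By replacing $u$ with $Q_\epsilon u$ and letting $\epsilon\to0$, we may assume that $V=\log Q_tu$ is smooth on $[0,1]\times\cX$. Use the Riemannian metric for which $\cA$ is the Laplacian plus a smooth drift. Let $\mathcal D=\partial_t-\cA-2\nabla V\cdot\nabla$. Then $\mathcal DV=-|\nabla V|^2$, and Bochner's formula gives
\[
\mathcal D|\nabla V|^2\le-2|\nabla^2V|^2+C|\nabla V|^2 .
\]
Let $\nu$ be the inward normal. Since $\partial_\nu V=0$, the derivative $\partial_\nu|\nabla V|^2$ is a multiple of the second fundamental form evaluated at $\nabla V$. It is thus at least $-C_1|\nabla V|^2$. Choose a smooth $\omega\ge1$ with $\partial_\nu\omega\ge C_1\omega$ on $\partial\cX$. The cross term containing $\nabla^2V$ is absorbed by Young's inequality, and we get
\[
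\mathcal D(\omega|\nabla V|^2)\le C(|\nabla V|^2+|\nabla V|^3).
\]
Put $m=\sup_{t\le1,\,x}\sqrt t\,|\nabla V|$ and $A=C_2(1+m)$ with $C_2$ large. The function $H=t\omega|\nabla V|^2+AV$ then satisfies $\mathcal DH\le0$ and $\partial_\nu H\ge0$. By the maximum principle, $H\le A\log\sup u$. Hence $m^2\le C_2(1+m)\Lambda$, which gives $m\lesssim1+\Lambda$.

(c) For $t\ge1$, this is elliptic regularity. For $t\le1$, we use the classical method of tangential differentiation. Suppose first that $w$ vanishes near $\partial\cX$. Then $u=Q_tw$ is smooth on $[0,1]\times\cX$, and $\int\partial_tu\,\psi\,d\mu+\cE(u,\psi)=0$ for all smooth $\psi$.

The flow $\Theta_\tau$ of $Z$ consists of diffeomorphisms of $\cX$. Let $J_\tau$ be their Jacobians and put $u^\tau=u\circ\Theta_\tau$. Testing with $(\psi/J_\tau)\circ\Theta_\tau^{-1}$ gives
\[
\int\partial_tu^\tau\,\psi\,d\mu+\int\big(A_\tau\nabla u^\tau\cdot\nabla\psi+\psi\,B_\tau\cdot\nabla u^\tau\big)\,d\mu=0,
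\]
where $A_\tau$ and $B_\tau$ are smooth, $A_0=a$ and $B_0=0$. Differentiate $k$ times at $\tau=0$, write $u_i=Z^iu$, and then take $\psi=u_k$. With all norms in $L^2(\mu)$, we obtain
\[
\frac12\frac d{dt}\|u_k\|^2+\cE(u_k)\le C\sum_{i<k}\|\nabla u_i\|\big(\|\nabla u_k\|+\|u_k\|\big).
\]
Young's inequality, Gronwall's lemma and induction on $k$ yield
\[
\sup_{t\le1}\|u_k\|^2+\int_0^1\cE(u_k)\,dt\le C_k\sum_{i\le k}\|Z^iw\|^2 .
\]

For general $w$, apply this to $w^\epsilon=w\,\chi(\dist(\cdot,\partial\cX)/\epsilon)$, where $\chi$ is smooth, zero on $[0,1]$ and one on $[2,\infty)$. Near the boundary, $Z\dist$ is a smooth multiple of $\dist$. Hence $\|Z^iw^\epsilon\|_\infty\lesssim\|w\|_{C^k}$ for $i\le k$, uniformly in $\epsilon$. As $\epsilon\to0$, we have $w^\epsilon\to w$ in $L^2$. For each $t>0$, it follows that $Q_tw^\epsilon\to Q_tw$ with all derivatives.
\end{proof}

\section{Technical results on neural network approximations}\label{app:neural}
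We use one result from the literature, namely \cite[Theorem 5]{sh20}. For $\eta\in(0,1/2)$, every function in the unit ball of $C^k([0,1]^r)$ is uniformly within $\eta$ of a ReLU network with depth $O(\log(1/\eta))$, with widths and number of nonzero parameters $O(\eta^{-r/k}\log(1/\eta))$, and with parameters bounded by one. The constants depend only on $k$ and $r$.

This yields four rules for the cost defined in Section \ref{subsec:approx}. In all of them, the exponent $C$ must not depend on $k$, and all points have size at most $h^{-C}$.
\begin{enumerate}[label=(N\arabic*)]
\item \emph{A map on a box with sides $O(\log(1/h))$ that satisfies $\|F\|_{C^k}\le c_kh^{-C}$ for all $k$ has cost zero.} Rescale to the unit cube, take $\eta$ of order $h^{R+C+1}$, and choose $k$ so large that $(R+C+1)r/k<\delta$.

\item \emph{A sum of $h^{-\vartheta}\log^C(1/h)$ maps that have cost zero with uniform constants has cost $\vartheta$.} Approximate each term within $h^{R+\vartheta+1}$ and parallelise.

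\item \emph{Let $F$ take values in a box on which $F'$ is $h^{-C}$-Lipschitz. If both maps have cost $\vartheta$, so does $F'\circ F$.} Approximate $F$ within $h^{R+C}$ and clip the result to the box, which ReLU networks do exactly.

In particular, products of polynomially bounded maps preserve the cost. The logarithm on $[h^C,h^{-C}]$ has cost zero, because for $2^{-m}\le y\le2^m$,
\[
\log y=m\log2+\sum_{i=-m}^{m-1}\log\big(\tfrac12\vee(2^iy\wedge1)\big).
\]
The same is then true of every fixed real power $y^p=e^{p\log y}$.

\item Fix $\chi_0\in C_c^\infty((-1,1)^r)$ whose integer translates sum to one. Let $\mathcal Z\subset\Z^r$ have at most $h^{-d}\log^C(1/h)$ elements. \emph{Suppose that $\|\partial_i^kW\|_{L^2(j+[-1,1]^r)}\le c_kh^{-C}$ for all $j\in\mathcal Z$, $i\le r$ and $k\ge0$. Then $\tilde W=\sum_{j\in\mathcal Z}\chi_0(\cdot-j)W$ and its gradient have cost $d$ and are $h^{-C'}$-Lipschitz.}

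By the Leibniz rule, each term satisfies the same bounds on its pure derivatives. Plancherel's theorem extends these to mixed derivatives, and Sobolev embedding gives $C^k$ bounds $c_k'h^{-C}$. A term is unchanged if its argument is clipped to $j+[-1,1]^r$. Now apply (N1) and (N2).
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{lem:flow}]
\emph{Model (R).} Let $\cX_h=\{x:\dist(x,\partial\cX)\ge h^R\}$, with $\cX_h=\cX$ if there is no boundary. By a finite partition of unity, it suffices to treat $\chi w_t$ and $\chi\nabla w_t$, where $\chi$ is supported in a chart with coordinates $y$. We consider a boundary chart $\{y_d\ge0\}$ and set
\[
z=\big(y_1/h,\dots,y_{d-1}/h,\ (\log y_d)/h,\ \log t\big),\qquad W(z)=w_t(x).
\]
In an interior chart we use $z_d=y_d/h$ instead. Let $\mathcal Z$ be the set of lattice points within sup-distance one of the image of $(\operatorname{supp}\chi\cap\cX_h)\times[h^R,R\log(1/h)]$. It has $O(h^{-d}\log^2(1/h))$ elements.

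On the corresponding cubes, $\partial_{z_{d+1}}=t\partial_t$. For $i\le d$, the derivative $\partial_{z_i}$ is $h$ times one of the fields $\partial_{y_1},\dots,\partial_{y_{d-1}},y_d\partial_{y_d}$. After a fixed cutoff, these are smooth vector fields on $\cX$ that are tangent to the boundary. Lemma \ref{lem:heat}(c) gives $\|(hZ)^kw_t\|_{L^2(\mu)}\le c_k$ for each such field $Z$. The spectral theorem gives $\|(t\partial_t)^kw_t\|_{L^2(\mu)}\le c_k$. Since $dz\le h^{-C}\mu(dx)\,dt/t$ on these cubes, (N4) applies.

On $\cX_h\times[h^R,R\log(1/h)]$ we have
\[
\chi w_t=\chi\,\tilde W(z),\qquad\chi\nabla w_t=\chi\sum_{i\le d}(\partial_i\tilde W)(z)\,\nabla z_i .
\]
Extend $\chi$, $y$ and $\nabla y$ to smooth functions on $\R^D$, and clip $y_d$ from below at a small multiple of $h^R$. This does not alter the right-hand sides on $\cX_h$. By (N1) and (N3), the maps $\chi$, $z$ and $\nabla z$ have cost zero. The claim follows from (N3).

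\emph{Model (G).} Let $\cX_h=\{x:|x|^2\le C_R\log(1/h)\}$ with $C_R$ large. For $t\ge1$, the derivatives of order $k$ of \eqref{eq:mehler} in $(x,t)$ are bounded by $c_k(1+|x|)^{2k}$, uniformly for $y$ in compact sets. So (N1) applies directly. After gluing with a smooth cutoff in $t$, it remains to treat $t\le2$.

By a partition of unity and a rotation, we may assume that $w$ is supported on a graph $\{(u,\Gamma(u))\}$ with $\Gamma\in C_c^\infty(\R^d,\R^{D-d})$. We absorb the Jacobian into $w$. Put
\[
e^tx=(x',x''),\qquad\tau=\sqrt{e^{2t}-1},\qquad\zeta=\frac{x''-\Gamma(x')}\tau,\qquad z=(x'/h,\zeta,\log\tau).
\]
For $d=D$, the variable $\zeta$ is absent. By \eqref{eq:mehler}, $w_t(x)=\sigma_t^{-D}e^{|x|^2/2}W(z)$, where
\[
W(z)=\int_{\R^d}\exp\Big(-\frac12\Big|\frac{x'-u}\tau\Big|^2-\frac12\Big|\zeta+\frac{\Gamma(x')-\Gamma(u)}\tau\Big|^2\Big)w(u)\,du .
\]
Write $u=x'+\tau\eta$. The function $(\Gamma(x')-\Gamma(x'+\tau\eta))/\tau$ and all its $x'$-derivatives are $O(|\eta|)$. In particular, the exponential is at most $e^{-c(|\eta|^2+|\zeta|^2)}$.

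We compute powers of $\partial_\zeta$ and of $\tau\partial_\tau$ before this substitution, and powers of $h\partial_{x'}$ after it. In each case the integrand is multiplied by a factor of at most polynomial growth in $(\eta,\zeta)$, since $w$ is $h$-regular. For bounded $\tau$, this gives
\[
|\partial_{z_i}^kW|\le c_k\,e^{-c|\zeta|^2/2}.
\]
Apply (N4) to the lattice points near the relevant range of $(x'/h,\log\tau)$ that satisfy $|\zeta|\le C'\sqrt{\log(1/h)}$. There are at most $h^{-d}\log^C(1/h)$ of them. By choosing $C'$ large, we can make $W-\tilde W$ and its gradient smaller than any prescribed power of $h$ on that range. The maps $z$ and $\sigma_t^{-D}e^{|x|^2/2}$ and their spatial gradients are polynomially bounded and have cost zero, by (N1) and (N3). The chain rule and (N3) complete the proof.
\end{proof}

\end{document}
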